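\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}

\title{Gelation for a lattice system \\ of particles with arms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\proof{\noindent{\bf Proof:}\hskip10pt}
\def\proofof#1{\noindent{\bf Proof of #1:}\hskip10pt}
\def\QED{\hfill $\Box$\medskip}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\Q{\mathbb{Q}}
\def\Res{\mathcal{R}}
\def\cO{\mathcal{O}}
\def\cG{\mathcal{G}}
\def\cB{\mathcal{B}}
\def\cK{\mathcal{K}}
\def\lra{\leftrightarrow}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\maketitle

\begin{abstract}
Particles sit at the sites of $\Z^d$ and carry bounded i.i.d.\ numbers of arms, at least two each. Neighbors may bind by joining arms, each bond has activity $\beta$, and cycles are forbidden. We prove that a macroscopic polymer appears for large $\beta$ if and only if $d\geq 3$ and the particles with three or more arms have positive density, however small. The fraction of particles in that polymer then tends to $1$ as $\beta\to\infty$, while the finite polymers have infinite mean size. Gelation of acyclic polymers on $\Z^d$ was previously known only for the arboreal gas, in which the valence is unrestricted.
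\end{abstract}

\section{Introduction}

The classical theory of polymerization, due to Flory \cite{Flory} and Stockmayer \cite{Stock}, rests on two rules. A monomer can form only a limited number of bonds, and molecules contain no cycles. Its central prediction is gelation: if some monomers can form three bonds or more, then a molecule of macroscopic size appears once the reaction has gone far enough. The purpose of this work is to decide whether the prediction survives when the monomers are placed in space and can only bind to their neighbors.

Without geometry, the two rules lead to branching processes. In the grabbing particle system of Bertoin, Sidoravicius and Vares \cite{BSV}, particles have i.i.d.\ numbers of arms, the probability of a terminal forest is proportional to a product of weights attached to its vertices, and a typical polymer is asymptotically a critical or sub-critical Galton-Watson tree. Mean-field models with unoriented bonds do exhibit gelation; see Pittel, Woyczynski and Mann \cite{PWM} for equilibrium models, and Bertoin \cite{Bertoin} and Merle and Normand \cite{MN} for kinetic ones. For the configuration model with degree law $\mu$, Molloy and Reed \cite{MR} showed that there is a giant component when
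\begin{equation}\label{EMR}
\sum_{\ell}\ell(\ell-2)\mu(\ell)>0\,.
\end{equation}

On the lattice, the absence of cycles is a non-local constraint, and the usual monotonicity arguments of percolation theory are not available. The case which is understood is the {\it arboreal gas}, where every forest $F$ has weight $\beta^{|F|}$, so that the first of the two rules is dropped. Bauerschmidt, Crawford, Helmuth and Swan \cite{BCHS} proved that it never percolates on $\Z^2$. Bauerschmidt, Crawford and Helmuth \cite{BCH} proved that it percolates for $d\geq 3$ and $\beta$ large, and Halberstam and Hutchcroft \cite{HH} studied its infinite trees. The proof in \cite{BCH} is a renormalization group analysis around the uniform spanning tree, which is the limit $\beta=\infty$ and is a free fermionic field. A limit on the valence is not a small perturbation of that field. The case $\beta=\infty$ is then no longer determinantal, and with two arms per particle it is the uniform Hamiltonian path. As far as we know, gelation has not been proved for acyclic polymers on $\Z^d$ under any effective restriction of the valence.

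We shall show that, for a finitely supported law $\mu$ of the number of arms which gives no mass to $\{0,1\}$, gelation occurs on $\Z^d$ exactly when $d\geq 3$ and \eqref{EMR} holds. In particular the random forest of $\Z^3$ with degrees at most three has a giant tree at large activity. So does a melt of linear chains to which an arbitrarily small density of cross-linkers has been added.

The idea is to let each particle point its arms towards some of its neighbors. Given these choices, the forest is an arboreal gas on a random subgraph of the lattice. The main difficulty is that this subgraph is strongly dependent, and that nearly all of its vertices may have degree two. We show that it is nonetheless well connected beyond some scale which does not depend on $\beta$. For this we construct an auxiliary spanning forest given which the subgraph can be repaired locally at a bounded cost, and adapt the sprinkling argument of Benjamini and Tassion \cite{BT}.

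Section 2 presents the model and states the results. Section 3 relates it to the arboreal gas and to effective resistances. The local repairs are constructed in Section 4, and used in Section 5 to establish local connectivity. The theorems are proved in Section 6, which ends with a comparison with the mean-field picture.

\section{The particle system}

Let $d\geq 2$, and let $\mu$ be a probability measure on $\{2,3,\ldots\}$ with finite support. The particle at $v\in\Z^d$ has $\xi_v$ arms, where the $\xi_v$ are i.i.d.\ with law $\mu$. We call it {\it branching} if $\xi_v\geq 3$. Condition \eqref{EMR} then just means that
$$q:=\P(\xi_v\geq 3)>0\,.$$
We fix weights $w(x,k)\geq 0$ such that $w(x,k)>0$ if and only if $0\leq k\leq x$. When arms are distinguishable and equally reactive, $w(x,k)=x!/(x-k)!$ is the number of ways of assigning arms to $k$ bonds. The choice $w(x,k)={\bf 1}_{\{k\leq x\}}$ gives the arboreal gas conditioned to have degree at most $\xi_v$ at each $v$.

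A configuration in the cube $\Lambda_n=\{1,\ldots,n\}^d$ is a forest $F$, that is, a set of nearest-neighbor edges of $\Lambda_n$ without cycles. Given $\xi$ and the activity $\beta>0$, it has probability proportional to
\begin{equation}\label{Emodel}
\beta^{|F|}\prod_{v\in\Lambda_n}w(\xi_v,\deg_F(v))\,.
\end{equation}
We write ${\bf P}_n$ for the joint law obtained by sampling first $\xi$ and then $F$. The polymers are the trees of $F$. We denote by $T_v$ the one which contains $v$, by $|T_v|$ its number of particles, and we write $u\lra v$ when $T_u=T_v$. The {\it gel fraction} is
$$\gamma_n(\beta):=n^{-d}\,{\bf E}_n\Big(\max_{v\in\Lambda_n}|T_v|\Big)\,.$$

\begin{theorem}\label{T1}
{\rm (i)} If $d\geq 3$ and $q>0$, then
$$\lim_{\beta\to\infty}\ \liminf_{n\to\infty}\ \gamma_n(\beta)=1\,.$$
{\rm (ii)} If $d=2$ or $q=0$, then $\lim_{n\to\infty}\gamma_n(\beta)=0$ for every $\beta>0$. The same holds for any $d$ and $\mu$ when $\beta$ is small enough.
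\end{theorem}

Our second result concerns the polymer of a typical particle. Translate $F$ so as to bring a uniformly chosen site of $\Lambda_n$ to the origin. We call {\it local limit} any weak limit point of the resulting laws as $n\to\infty$. It is a translation invariant law on forests of $\Z^d$.

\begin{theorem}\label{T2}
Assume that $d\geq 3$ and $q>0$. For all large enough $\beta$, every local limit ${\bf P}$ satisfies
$${\bf P}(|T_0|=\infty)\geq\liminf_{n\to\infty}\gamma_n(\beta)>0
\qquad\hbox{and}\qquad
{\bf E}\big(|T_0|\,{\bf 1}_{\{|T_0|<\infty\}}\big)=\infty\,.$$
\end{theorem}

Distances and diameters refer to the supremum norm unless $|\cdot|_1$ is written. We use freely Kirchhoff's formula, Thomson's principle and Rayleigh's monotonicity for electrical networks; see \cite{LP}.

\section{Connection with the arboreal gas}

The arboreal gas on a finite graph with conductances $y_e\geq 0$ is the law which gives to each forest $F$ a probability proportional to $\prod_{e\in F}y_e$. We first write \eqref{Emodel} as a mixture of such laws, in the spirit of the Edwards-Sokal coupling \cite{ES}.

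Let $0<\delta<1$. A {\it state} of a particle with $x$ arms is a function from its $2d$ incident edges to $\{0,\delta,1/\delta\}$ which is nonzero on at most $x$ edges. We think of the latter as the edges along which the particle points an arm.

\begin{lemma}\label{L1}
If $\delta$ is small enough, then for each $x$ in the support of $\mu$ there are weights $\pi_x(a)$, strictly positive for every state $a$, such that for every set $I$ of incident edges
$$w(x,|I|)=\sum_a\pi_x(a)\prod_{e\in I}a(e)\,.$$
\end{lemma}

\proof Let $\mathcal I$ be the family of sets of at most $x$ incident edges. For $I\subset A\in\mathcal I$, put
$$w_A(I)=w(x,|I|)\,/\,{\rm Card}\{A'\in\mathcal I: A'\supset I\}>0\,,$$
and put $w_A(I)=0$ if $I\not\subset A$. Then $w(x,|I|)=\sum_{A\in\mathcal I}w_A(I)$ for every $I$. For $J\subset A$, consider the state $a$ which equals $1/\delta$ on $J$, $\delta$ on $A\setminus J$ and $0$ elsewhere. The function
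$$I\mapsto\prod_{e\in I}a(e)\Big/\prod_{e\in A}(1+a(e))$$
vanishes unless $I\subset A$, and tends to ${\bf 1}_{\{I=J\}}$ as $\delta\to0$. For small $\delta$, these functions thus form a basis of the space of functions on the subsets of $A$, and the coordinates of $w_A$ in this basis tend to the positive numbers $w_A(J)$. \QED

We fix such a $\delta$ from now on. For a family of states $a=(a_v)$, set
$$\pi(a)=\prod_v\pi_{\xi_v}(a_v)\,,\qquad c_e(a)=a_u(e)\,a_v(e)\quad\hbox{for } e=\{u,v\}\,.$$
Let $H=H(a)$ be the graph of {\it available} edges, those with $c_e>0$. Note that $\delta^2\leq c_e\leq\delta^{-2}$ on $H$, and that $v$ has degree at most $\xi_v$ in $H$. By Lemma \ref{L1} we may extend ${\bf P}_n$ so that, given $\xi$, the pair $(a,F)$ has probability proportional to
\begin{equation}\label{Ejoint}
\pi(a)\prod_{e\in F}\beta c_e(a)\,.
\end{equation}
Given $\xi$ and $a$, the forest is then the arboreal gas with conductances $\beta c_e$.

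We next compare connection probabilities with effective resistances. The second bound below only involves a sub-network. This will be essential, since connection probabilities are not known to be monotone in the conductances. Its proof follows Disertori, Spencer and Zirnbauer \cite{DSZ} in combining a Ward identity with a resistance estimate, and uses a change of variables due to Sabot, Tarr\`es and Zeng \cite{STZ}.

\begin{lemma}\label{L2}
Consider the arboreal gas on a finite network with conductances $y$.

\noindent{\rm (i)} If $\Res(u,v)$ denotes the effective resistance, then $\P(u\lra v)\leq 1/(1+\Res(u,v))$.

\noindent{\rm (ii)} Let $V_0$ be a set of vertices such that all the effective resistances of the network induced on $V_0$ are at most $\rho<1/5$. Then $\P(u\lra v)\geq\sqrt{1-5\rho}$ for all $u,v\in V_0$.
\end{lemma}

\proof (i) Let $u\neq v$. Condition on the vertex set $U$ of $T_u\cup T_v$ and on the forest outside $U$. The configurations with $u\lra v$ are the spanning trees of $U$. The others are the spanning forests of $U$ with two trees which separate $u$ from $v$. If the first class is not empty, then by Kirchhoff's formula the weight of the second divided by that of the first is the effective resistance in the network induced on $U$. This is at least $\Res(u,v)$.

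(ii) We may assume that the network is connected. Let $V$ be its vertex set and fix $o\in V_0$. For $t\in\R^V$ with $t_o=0$, let $L_t$ be the (positive semi-definite) Laplacian matrix for the conductances $y_{ij}e^{t_i+t_j}$, let $L_t^o$ be its restriction to $V\setminus\{o\}$, and let $\Res_t$ be the corresponding effective resistance. Write $\langle\cdot\rangle$ for the expectation under the probability density proportional to
\begin{equation}\label{Emagic}
\exp\Big(-\sum_{\{i,j\}}y_{ij}\cosh(t_i-t_j)\Big)\,\Big(e^{-2\sum_i t_i}\det L_t^o\Big)^{3/2}.
\end{equation}
All exponential moments of $t$ are finite. The integral formula of \cite{BCHS} (stated in its Section 1.1, and proved for general conductances in its Section 2) asserts that $\P(o\lra v)=\langle e^{t_v}\rangle$. We claim that
\begin{equation}\label{Eward}
\langle e^{-2t_v}\rangle=1+5\,\langle\Res_t(o,v)\rangle\,.
\end{equation}

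Let $v\neq o$ and $U=V\setminus\{o,v\}$. Put $D_i=\sum_j y_{ij}e^{t_j-t_i}$, and let $A$ be the symmetric matrix with diagonal entries $D_i$ and off-diagonal entries $-y_{ij}$. Then $(L_t)_{ij}=e^{t_i}A_{ij}e^{t_j}$. So $A$ annihilates the vector $(e^{t_i})$, and its restriction $A_U$ is positive definite.

For fixed $t_v$, the map $t_U\mapsto D_U$ is a bijection from $\R^U$ onto the set of those $D_U$ for which $A_U$ is positive definite, a set which does not depend on $t_v$. Indeed, its inverse is given by
$$(e^{t_i})_{i\in U}=A_U^{-1}\,(y_{Uo}+e^{t_v}y_{Uv})\,.$$
The right-hand side is positive because $A_U^{-1}$ has nonnegative entries, which are positive within each connected component of $U$, and each component is adjacent to $o$ or $v$. The Jacobian of the map is $\det A_U$ in absolute value, which is a function of $D_U$.

The Schur complement of $A_U$ in $A$ is a $2\times2$ matrix with off-diagonal entry $-y_*$, where $y_*=y_{ov}+y_{oU}A_U^{-1}y_{Uv}>0$ is a function of $D_U$. It annihilates $(1,e^{t_v})$, so its diagonal entries are $y_*e^{t_v}$ and $y_*e^{-t_v}$. These differ from $D_o$ and $D_v$ by functions of $D_U$. Hence, for some function $f$,
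$$\sum_{\{i,j\}}y_{ij}\cosh(t_i-t_j)=\frac12\sum_iD_i=y_*\cosh t_v+f(D_U)\,,$$
$$e^{-2\sum_it_i}\det L_t^o=y_*e^{-t_v}\det A_U\,,\qquad \Res_t(o,v)=e^{-t_v}/y_*\,.$$
Given $D_U$, the density of $t_v$ is thus proportional to $\exp(-y_*\cosh s-3s/2)$. The derivative of $\exp(-y_*\cosh s-5s/2)$ has integral zero, which means that
$$\langle e^{-2t_v}\mid D_U\rangle=1+\frac5{y_*}\langle e^{-t_v}\mid D_U\rangle\,.$$
This proves \eqref{Eward}.

Now let $m=\max_{v\in V_0}\langle e^{-2t_v}\rangle$. For $v\in V_0$ there is a unit flow $\theta$ from $v$ to $o$ within $V_0$ such that $\sum\theta_{ij}^2/y_{ij}\leq\rho$. By Thomson's principle and the Cauchy-Schwarz inequality,
$$\langle\Res_t(o,v)\rangle\leq\sum_{\{i,j\}}\frac{\theta_{ij}^2}{y_{ij}}\,\langle e^{-t_i-t_j}\rangle\leq\rho m\,.$$
So \eqref{Eward} yields $m\leq 1+5\rho m$, and Jensen's inequality gives $\langle e^{t_v}\rangle\geq m^{-1/2}\geq\sqrt{1-5\rho}$. \QED

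\section{Local repairs}

In this section and the next we assume that $q>0$. We wish to modify the states in a bounded region so that $H$ becomes connected there, without losing any existing connection. A cube is not a suitable region, because a particle at a corner may have to serve more outside neighbors than it has arms. We use instead the region between two of the spheres
$$S_k=\{x\in\Z^d:|x|_1=k\}\,.$$
Every edge of the lattice joins two consecutive spheres. Call {\it segment} of $S_k$ any subset of $S_k$ of the form $\{z+j(\pm e_i\pm e_l):0\leq j<\ell_k\}$, where $e_i\neq e_l$ are coordinate vectors and $\ell_k=\lfloor k/(4d^4)\rfloor$. The first step is to check that sparse branching particles can absorb the growth of the spheres.

\begin{lemma}\label{L3}
Let $k\geq 4d^4$, and let $Y\subset S_k$ meet every segment of $S_k$. One can assign to each site of $S_{k+1}$ a neighbor in $S_k$, called its parent, in such a way that each site of $Y$ has one or two children and each other site of $S_k$ has exactly one.
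\end{lemma}

\proof By the integrality theorem for flows, it suffices to find a fractional assignment. That is, each $x\in S_{k+1}$ should share a unit mass among its neighbors in $S_k$, so that the mass received lies in $[1,2]$ on $Y$ and equals $1$ elsewhere.

Put $m=\lfloor k/(2d)\rfloor\geq\ell_k$ and $s(x)=\sum_i(|x_i|-m)^+$, so that $s\geq k/2$ on $S_k\cup S_{k+1}$. To begin with, let $x$ give the mass $(|x_i|-m)^+/s(x)$ to the neighbor obtained by decreasing $|x_i|$ by one. If $z\in S_k$ has $n(z)$ coordinates with $|z_i|\geq m$, then $n(z)\geq1$ and $z$ receives
$$\sum_{i:\,|z_i|\geq m}\frac{|z_i|+1-m}{s(z)+1}=1+\frac{n(z)-1}{s(z)+1}\,.$$
The excess over $1$ lies in $[0,2d/k]$, and vanishes unless $n(z)\geq2$.

When $n(z)\geq 2$, pick $i$ with $|z_i|$ maximal and $l\neq i$ with $|z_l|\geq m$. For $0\leq j<\ell_k$, let $z^j$ be obtained from $z$ by increasing $|z_i|$ and decreasing $|z_l|$ by $j$. These sites form a segment, along which no sign changes. Let $x^j\in S_{k+1}$ be obtained from $z^j$ by increasing $|z^j_i|$ by one. It is adjacent to $z^j$ and $z^{j+1}$, and it initially gives a mass at least $1/d$ to $z^j$. We move the excess of $z$ to the first site of this segment which belongs to $Y$, by letting each $x^j$ on the way give that much less to $z^j$ and that much more to $z^{j+1}$.

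A given site lies on at most $d^2\ell_k$ of these segments, since $z$ is determined by $z^j$, $i$, $l$ and $j$. The total excess which starts at, passes through or ends at a site is therefore at most $d^2\ell_k\cdot2d/k\leq1/(2d)$. So all the masses remain nonnegative, and the new assignment has the required properties. \QED

For integers $r$ and $R\geq r+3$, define the {\it shell} centered at $z\in\Z^d$ and its interior by
$$D_z=\{x:r\leq|x-z|_1\leq R\}\,,\qquad D_z^\circ=\{x:r<|x-z|_1<R\}\,.$$
The edges of $D_z$ are exactly the edges with an endpoint in $D_z^\circ$. Say that $z$ is {\it favorable} if there is a connected subgraph $G_z$ of the lattice, with vertex set $D_z$, in which each $v\in D_z^\circ$ has degree at most $\xi_v$ and each $v\in D_z\setminus D_z^\circ$ has degree one. This depends only on the arms in $D_z$.

\begin{lemma}\label{L4}
There are constants $c,C>0$ such that for every large $r$, one can choose $R$ with $r+3\leq R\leq Cr^{d-1}$ and $\P(0\hbox{ is not favorable})\leq e^{-cr}$.
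\end{lemma}

\proof Let $N=|S_{r+1}|$, $M=\lceil 2N/q^3\rceil$ and $R=r+1+2M$. We draw $G_0$ sphere by sphere. First join each $x\in S_r$ to $x+e_1$ if $x_1\geq0$, and to $x-e_1$ otherwise; this is an injection into $S_{r+1}$. Then for $k=r+1,\ldots,R-1$, join each site of $S_{k+1}$ to its parent given by Lemma \ref{L3}. Here $Y$ is the set of branching particles of $S_k$, except for at most two {\it reserved} sites specified below. We stop and declare failure if some segment of $S_k$ contains fewer than three branching particles. The number of segments involved is polynomial in $r$, so the probability of failure is exponentially small.

Every site has a child. So when the graph has been drawn up to $S_k$, each of its components meets $S_k$. There are $N$ components for $k=r+1$, and this number never increases.

At each of the $M$ levels $k=r+1,r+3,\ldots,R-2$, if the graph drawn up to $S_k$ is not connected, we attempt to merge two components. Any two sites of $S_k$ are linked by a chain in which consecutive sites have a common neighbor in $S_{k+1}$: move one unit at a time from one coordinate to another. We can therefore select $z,z'\in S_k$ in different components with a common neighbor $x\in S_{k+1}$. We reserve these three sites, so that each of them will have exactly one child. The attempt succeeds if all three are branching. In that case, once the parent of $x$ has been chosen, we also join $x$ to one of $z,z'$ which is not in the component of that parent.

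The triple $(z,z',x)$ can be chosen as a function of the arms on the spheres $S_j$ with $j<k$. Each attempt therefore succeeds with conditional probability $q^3$. The probability that the construction is completed and gives a disconnected graph is thus at most $\P({\rm Bin}(M,q^3)<N)\leq e^{-N/4}$.

Finally, the sites of $S_r$ and $S_R$ have degree one. Any other site has degree at most two, unless it has two children or is an endpoint of a merging edge. Then it is branching and has degree at most three. \QED

We fix a graph $G_z$ for each favorable $z$. Given states $a$, call a site $v\in D_z$ {\it active} if it belongs to $D_z^\circ$, or if $a_v$ is nonzero on some edge of $D_z$. Let $E_z$ be the set of edges of $D_z$ with two active endpoints. The {\it repaired} configuration $a^z$ is obtained by redefining $a_v(e)$, for every active site $v$ and every edge $e$ of $D_z$ at $v$, as $\delta$ if $e\in G_z$ and $0$ otherwise. The degree conditions on $G_z$ ensure that the result is again a family of states. The active sites do not change, and $(a^z)^z=a^z$. Since inactive sites are leaves of $G_z$, we have the following.
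\begin{itemize}
\item[(R1)] The conductances $c(a)$ and $c(a^z)$ agree outside $E_z$.
\item[(R2)] All the active sites are connected within $D_z$ in the graph $H(a^z)$.
\end{itemize}

\section{Local connectivity of the available edges}

Let $0<\eta<1/2$. A {\it block} is a cube $B$ of side $L$, and $jB$ denotes the concentric cube of side $jL$. Call $B$ {\it good} if some cluster of the restriction of $H$ to $7B$ contains all the sites of $3B$ except at most $\eta L^d$, and {\it bad} otherwise. This section is devoted to the following estimate, in which it is crucial that $L$ does not depend on $\beta$.

\begin{lemma}\label{L5}
For every $\eta$ and every $p>0$, there are $L$ and $\beta_0$ with the following property. If $\beta\geq\beta_0$ and $B^1,\ldots,B^k$ are blocks such that the cubes $7B^i$ are disjoint and contained in $\Lambda_n$, then
$${\bf P}_n(B^1,\ldots,B^k\hbox{ are bad})\leq p^k\,.$$
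\end{lemma}

We first reduce this to a statement at $\beta=\infty$. Let $\Delta=7B$, and let $\partial\Delta$ be the set of its sites which have a neighbor outside. A {\it boundary condition} $\omega$ consists of states on $\partial\Delta$ and of a partition of $\partial\Delta$. We write $\Delta/\omega$ for the graph in which each class of the partition is identified to a point. From now on {\it components} are always taken in $\Delta/\omega$, whereas {\it clusters} are taken in $\Delta$ without identifications.

Condition \eqref{Ejoint} on $\xi$, on the states outside $\Delta\setminus\partial\Delta$, and on the edges of $F$ which are not edges of $\Delta$. This determines a boundary condition, the partition being induced by these edges. The remaining states have a law proportional to
$$\pi(a)\sum_{F\ {\rm forest\ of}\ \Delta/\omega}\ \prod_{e\in F}\beta c_e(a)\,.$$
Call $a$ {\it optimal} if $H(a)$ has the least possible number of components, given $\xi$ and $\omega$. For conductances $c$, let $\tau(c)$ be the sum of $\prod_{e\in X}c_e$ over the {\it maximal forests} $X$, those which consist of a spanning tree of each component of $\{e:c_e>0\}$. As $\beta\to\infty$, the conditional law converges to
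$$\Q(a)=\Q^{\xi,\omega}(a)\ \propto\ \pi(a)\,\tau(c(a))\,{\bf 1}_{\{a\ {\rm optimal}\}}\,.$$
We write $\overline\Q(\cdot)=\E\big(\max_\omega\Q^{\xi,\omega}(\cdot)\big)$, where the expectation is over $\xi$; this set function is subadditive. We shall prove that for a suitable $L$,
\begin{equation}\label{Egoal}
\overline\Q(B\hbox{ is bad})\leq p/2\,.
\end{equation}

Fix $r$ and $R$ as in Lemma \ref{L4}, with $r$ to be chosen below, and put $\varepsilon=e^{-cr}$. A {\it center} is a site $z$ with $D_z\subset\Delta\setminus\partial\Delta$. By (R1) and (R2), a repair can only merge components. Hence:
\begin{itemize}
\item[(R3)] If $a$ is optimal and $z$ is a favorable center, then $a^z$ is optimal and $H(a^z)$ has the same components as $H(a)$. In particular, the active sites of $D_z$ lie in one component of $H(a)$.
\end{itemize}

We now enlarge the probability space. Let $t_*=\lceil\log_2|\Delta|\rceil$. A {\it marking} of $a$ is a set $M$ of favorable centers $z$ such that $a^z=a$, with disjoint shells, each carrying a label in $\{1,\ldots,t_*\}$. Given $a$, we pick a marking $M$ with probability $(\varepsilon/t_*)^{|M|}/\Xi(a)$, where $\Xi(a)$ is the normalization. A subset of a marking is a marking, so
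\begin{equation}\label{Emarks}
\Q(z_1,\ldots,z_k\hbox{ are marked}\mid a)\leq\varepsilon^k
\end{equation}
for distinct centers $z_i$. Given $(a,M)$, we set
$$c^+=c(a)+\sum_{z\in M}{\bf 1}_{E_z}$$
and pick a maximal forest $X$ for $c^+$ with probability $\prod_{e\in X}c_e^+/\tau(c^+)$. By (R2), the supports of $c^+$ and $c(a)$ have the same clusters and the same components. Unlike $F$, the forest $X$ may violate the valence constraints inside marked shells. This is what allows it to stay unchanged during a repair.

\begin{lemma}\label{L6}
There is $\kappa>0$, which may depend on $r$ but not on $L$, $\xi$ or $\omega$, with the following property. Suppose that $\Q(a,M,X)>0$. Let $z$ be a favorable center whose shell is disjoint from the marked shells, and let $M'$ be obtained from $M$ by adding $z$ with any label. Then
$$\Q(a^z,M',X)\geq\frac{\kappa}{t_*}\,\Q(a,M,X)\,.$$
\end{lemma}

\proof Up to normalization,
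$$\Q(a,M,X)=\pi(a)\cdot\frac{(\varepsilon/t_*)^{|M|}}{\Xi(a)}\cdot\prod_{e\in X}c_e^+\cdot\frac{\tau(c)}{\tau(c^+)}\,.$$
Write $\tilde c$ and $\tilde c^+$ for the conductances associated with $(a^z,M')$. By (R3), $a^z$ is optimal, and all the conductances which appear in this proof have the same components. Clearly $M'$ is a marking of $a^z$.

The ratio $\pi(a^z)/\pi(a)$ is bounded below, because only the states in $D_z$ change. Removing from a marking of $a^z$ the marks within distance $2R$ of $z$ gives a marking of $a$, so $\Xi(a^z)\leq(1+\varepsilon)^{(4R+1)^d}\Xi(a)$. Next, $\tilde c^+=c^+$ outside $E_z$, while $\tilde c^+\geq1\geq\delta^2c^+$ on $E_z$. Thus $X$ is still a maximal forest, and its weight decreases by at most a bounded factor.

It remains to treat the last ratio. If the endpoints of $e$ lie in one component for the conductances $y$, Kirchhoff's formula reads
\begin{equation}\label{Ekirch}
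\tau(y+s{\bf 1}_e)=\tau(y)\,(1+s\,\Res_y(e))\,,
\end{equation}
where $\Res_y(e)$ is the effective resistance between these endpoints in $\Delta/\omega$. Let $K=1+\delta^{-2}$. We claim that, for some $C=C(r)$,
$$\frac{\tau(\tilde c^+)}{\tau(c^+)}
\leq\frac{\tau(c^++K{\bf 1}_{E_z})}{\tau(c^+)}
\leq\frac{\tau(c+K{\bf 1}_{E_z})}{\tau(c)}
\leq\frac{\tau(\tilde c+2K{\bf 1}_{E_z})}{\tau(c)}
\leq C\,\frac{\tau(\tilde c)}{\tau(c)}\,.$$
The first and third inequalities hold because the conductances increase. For the second, add the edges of $E_z$ one at a time, and use \eqref{Ekirch} with Rayleigh's monotonicity, since $c\leq c^+$. For the fourth, use \eqref{Ekirch} again, together with the bound $\Res_{\tilde c}(e)\leq\delta^{-2}|D_z|$ for $e\in E_z$, which follows from (R2). So the last ratio decreases at most by the factor $C$. \QED

We next show that repairs are possible nearly everywhere. Call a center a {\it defect} if it is unfavorable or marked. Let $\cO$ be the set of sites of $\Z^d$ within distance $4R$ of a defect, and let $W$ be the infinite connected component of $\Z^d\setminus\cO$. Every edge has both endpoints in $D_z^\circ$ for some $z$. So, as soon as $L>2R$:
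\begin{itemize}
\item[(R4)] If the endpoints of an edge lie in $5B\setminus\cO$, then they lie in $D_z^\circ$ for a favorable center $z$ whose shell is disjoint from the marked shells.
\end{itemize}

Two sites are $*$-adjacent if they are at distance one. We shall use two facts about a finite set $A\subset\Z^d$, due to Deuschel and Pisztora and to Kesten; see Tim\'ar \cite{Timar}. Call a site {\it exterior} if it can be joined to infinity by a nearest-neighbor path which avoids $A$.
\begin{itemize}
\item[(B1)] If $A$ is connected, the exterior sites adjacent to $A$ form a $*$-connected set.
\item[(B2)] If $A$ is $*$-connected, the exterior sites $*$-adjacent to $A$ form a connected set.
\end{itemize}
Let $s=\lceil(\log L)^2\rceil$, and let $\mathcal S$ be the event that all the $*$-connected components of $\cO$ have diameter at most $s$ and that $|3B\setminus W|\leq\eta L^d$.

\begin{lemma}\label{L7}
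If $r$ is large enough, then $\limsup_{L\to\infty}\overline\Q(\mathcal S^c)\leq p/4$.
\end{lemma}

\proof Put $\alpha=2\varepsilon(40R)^d$. By Lemma \ref{L4}, $R\alpha\to0$ as $r\to\infty$, and we may assume $\alpha\leq1/2$. We first check that for every site $v$ and every $k\geq0$,
\begin{equation}\label{Epeierls}
\overline\Q(v\hbox{ lies in a $*$-component of $\cO$ of diameter}\geq k)\leq\alpha^{h+1}\,,\qquad h=\lfloor k/(22R)\rfloor\,.
\end{equation}
On this event, a $*$-path in $\cO$ goes from $v_0=v$ to distance at least $k/2$. Let $v_{i+1}$ be the site which follows its last visit to the ball of radius $10R$ around $v_i$. This defines at least $v_0,\ldots,v_h$, and these sites are at mutual distances larger than $10R$. Pick a defect $z_i$ within distance $4R$ of $v_i$. The shells $D_{z_i}$ are disjoint, and consecutive $z_i$ are within distance $19R$. There are at most $(40R)^{d(h+1)}$ such sequences of centers. By \eqref{Emarks}, the $\Q$-probability that a given one consists of defects is at most $\prod_i({\bf 1}_{\{z_i\ {\rm unfavorable}\}}+\varepsilon)$, whatever $\omega$ is. By independence of the arms, this has mean at most $(2\varepsilon)^{h+1}$, which proves \eqref{Epeierls}.

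Each $*$-component of $\cO$ meets $\Delta$. So the first condition in $\mathcal S$ fails with $\overline\Q$-probability at most $|\Delta|\,2^{-s/(22R)}$, which tends to $0$.

Suppose next that $v\notin W$. Either $v\in\cO$, or $v$ lies in a finite connected component of $\Z^d\setminus\cO$. In the latter case (B1) provides a $*$-connected subset of $\cO$ which meets both half-lines from $v$ in the directions $\pm e_1$. In either case, for some $k\geq0$ the site $v+ke_1$ lies in a $*$-component of diameter at least $k$. Summing \eqref{Epeierls} gives $\overline\Q(v\notin W)\leq44R\alpha$. By Markov's inequality, the second condition in $\mathcal S$ fails with $\overline\Q$-probability at most $44\cdot3^dR\alpha/\eta$, which is less than $p/4$ for large $r$. \QED

We fix such an $r$. As in \cite{BT}, we now merge clusters in a logarithmic number of rounds. The labels play the role of the rounds, and Lemma \ref{L6} replaces independent sprinkling.

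\medskip
\proofof{Lemma \ref{L5}} Let $J=\lfloor\sqrt L\rfloor$ and $m=t_*(J+1)$, and let $B_j$ be the cube of sites within distance $j(s+3)$ of $3B$. We take $L$ so large that $B_{m+1}\subset5B$ and $s\geq2R$. For $0\leq t\leq t_*$, let $X_t$ be the union of $X$ and of the sets $E_z$ for the marks $z$ with label at most $t$. Each cluster of $X_t$ is contained in a cluster of $H$.

\medskip
\noindent{\it Step 1: a cluster with a large boundary is merged in the next round.}
For $1\leq t\leq t_*$ and $0\leq j<m$, let $\cB_{t,j}$ be the event that some cluster $K$ of $X_{t-1}$ has the following two properties.
\begin{itemize}
\item[(a)] At least $J$ lattice edges with both endpoints in $B_j\setminus\cO$ join $K$ to its complement.
\item[(b)] There is no mark $z$ with label $t$ such that $D_z\subset B_{j+1}$ and $D_z^\circ$ meets both $K$ and its complement.
\end{itemize}
For each triple $(a,M,X)$ in this event, fix such a $K$. By (R4), each edge in (a) yields a center $z$ to which Lemma \ref{L6} applies, such that $D_z\subset B_{j+1}$ and $D_z^\circ$ meets both $K$ and its complement. Among these centers we can select $J'=\lfloor J/C\rfloor$ whose shells are disjoint; here and below $C$ does not depend on $L$, $\xi$ or $\omega$.

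Let $k=2d+4$. For any $k$ of the selected centers, perform the repairs and add the marks with label $t$. By Lemma \ref{L6}, this multiplies the probability of the triple by at least $(\kappa/t_*)^k$. It does not change $X_{t-1}$. Given the new triple, there are therefore at most $|\Delta|$ possibilities for $K$. Given $K$, property (b) identifies the $k$ new marks, and there are at most $C^k$ possibilities for the former states on their shells. Hence
$$\binom{J'}{k}\Big(\frac{\kappa}{t_*}\Big)^k\,\Q(\cB_{t,j})\leq C^k|\Delta|\,.$$
So $\Q(\cB_{t,j})=O(L^{-2}(\log L)^k)$, uniformly in $\xi$ and $\omega$. There are $t_*m=o(L)$ pairs $(t,j)$, so the union $\cB$ of these events satisfies $\overline\Q(\cB)\to0$ as $L\to\infty$. In Steps 2 and 3 we work on $\mathcal S\setminus\cB$ and show that $B$ is good.

\medskip
\noindent{\it Step 2: nested surfaces which avoid the defects.}
For $0\leq j\leq m$, let $A_j$ be the union of $B_j$ and of the $*$-components of $\cO$ within distance one of $B_j$. Let $\Sigma_j$ be the set of exterior sites $*$-adjacent to $A_j$. It is connected by (B2), disjoint from $\cO$, and contained in $B_{j+1}\setminus B_j$. A path which starts in $B_j$ meets $\Sigma_j$ before it first leaves $B_{j+1}$, namely just after its last visit to $A_j$ before that time. Further, $\Sigma_j\subset W$, for otherwise (B1) would produce a $*$-connected subset of $\cO$ with diameter larger than $L$.

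By (R3) and (R4), the endpoints of any edge of $5B\setminus\cO$ lie in the same component of $H$. So $\Sigma_m$ lies in one component, which we denote by $\cG$. Following a path in $W$ until it meets $\Sigma_m$, we see that $W\cap3B\subset\cG$.

\medskip
\noindent{\it Step 3: halving the number of clusters.}
We claim that $\cG\cap3B$ lies in a single cluster of $X_{t_*}$. Recall that $X$ contains a spanning tree of $\cG$ in $\Delta/\omega$. So either $\cG$ is a single cluster of $X$, and the claim holds, or every cluster of $X$ in $\cG$ meets $\partial\Delta$. Assume the latter.

Let $n_t(j)$ be the number of clusters of $X_t$ which lie in $\cG$ and meet $B_j$. Then, for $1\leq t\leq t_*$ and $j+J+1\leq m$,
\begin{equation}\label{Ehalf}
n_t(j)\leq\max\Big(1,\ \frac12\,n_{t-1}(j+J+1)\Big)\,.
\end{equation}
This is clear if $n_{t-1}(j)\leq1$. Otherwise, each of the clusters counted by $n_{t-1}(j)$ meets each of the $J$ disjoint connected sets $\Sigma_j,\ldots,\Sigma_{j+J-1}$, so none of these clusters contains one of these sets. Each such cluster $K$ thus has property (a) in $B_{j+J}$. Since $\cB_{t,j+J}$ does not occur, some mark with label $t$ joins $K$ in $X_t$ to another cluster of $X_{t-1}$, which lies in $\cG$ and meets $B_{j+J+1}$. So every cluster counted by $n_t(j)$ contains at least two of those counted by $n_{t-1}(j+J+1)$, and \eqref{Ehalf} follows.

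By iteration, $n_{t_*}(0)\leq\max(1,2^{-t_*}|\Delta|)=1$, as claimed. Thus $W\cap3B$ lies in a single cluster of $H$, and $B$ is good. Together with Lemma \ref{L7} and Step 1, this proves \eqref{Egoal} for large $L$.

\medskip
\noindent{\it Step 4: back to finite activity.}
Fix such an $L$. There are finitely many boundary conditions and finitely many values of $\xi$ on $\Delta$, so the convergence to $\Q^{\xi,\omega}$ is uniform. For $\beta$ larger than some $\beta_0$, the conditional probability that $B$ is bad is therefore at most
$$\phi_B(\xi)=\max_\omega\Q^{\xi,\omega}(B\hbox{ is bad})+p/2\,,$$
whatever the configuration outside. By successive conditioning, the probability given $\xi$ that $B^1,\ldots,B^k$ are bad is at most $\prod_i\phi_{B^i}(\xi)$. The factors are independent and have mean at most $p$. \QED

\section{Asymptotic behavior of the largest polymer}

To apply Lemma \ref{L2}(ii), we need a set of good blocks within which {\it all} resistances are bounded. The giant cluster of good blocks will not do, since it may contain long dangling parts. We extract a subset by a hierarchical construction of a kind which is classical in multiscale analysis.

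\begin{lemma}\label{L8}
Let $d\geq3$. There are constants $b$ and $\Res_*$, depending only on $d$, with the following property. Let $N\geq b$, and suppose that the sites of $\{1,\ldots,N\}^d$ are declared good or bad in such a way that every set $A$ is entirely bad with probability at most $p_1^{|A|}$, where $b^{4d}p_1\leq1/2$. Then there is a random set $\cK$ of good sites such that $\P(x\notin\cK)\leq2b^{4d}p_1$ for every $x$, and such that all the effective resistances of the graph induced on $\cK$, with unit conductances, are at most $\Res_*$.
\end{lemma}

\proof Let $b\geq4$ be an integer. We define nested partitions of $\{1,\ldots,N\}$ into intervals, starting from the singletons at level $0$. As long as there are at least $b^2$ intervals, we group them into runs of $b$ consecutive ones, the last run absorbing the remainder. When fewer than $b^2$ are left, we group them all into one. A {\it cell} of level $k$ is a product of intervals of level $k$. Its children, the cells of level $k-1$ which it contains, form a box with sides between $b$ and $2b$, or between $b$ and $b^2$ for the top cell.

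A cell of level $k\geq1$ is bad if it has at least two bad children, and good otherwise. A bad cell of level $k$ is thus the root of a binary tree of cells whose leaves are $2^k$ distinct bad sites. There are at most $b^{4d(2^k-1)}$ such trees, so a given cell is bad with probability at most $(b^{4d}p_1)^{2^k}$. Let $\cK$ be the set of sites $x$ such that all the cells containing $x$ are good. Summing over $k$ gives the bound on $\P(x\notin\cK)$.

To each good cell $\sigma$ we attach a probability measure $\nu_\sigma$ on sites. It is the Dirac mass at level $0$, and otherwise the average of the measures of the good children of $\sigma$. We claim that, for $b$ large enough, the following holds. {\it If $\sigma$ and $\sigma'$ are good cells of level $k$ which share a face, there is a flow from $\nu_\sigma$ to $\nu_{\sigma'}$, within the union of their supports, with energy at most $4^{-k}$.}

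This is clear for $k=0$. Let $\sigma$ and $\sigma'$ have level $k+1$. Their children form a box with sides between $b$ and $4b$, in which at most two are bad. Join a uniform good child of $\sigma$ to an independent uniform good child of $\sigma'$ by the path which adjusts the coordinates one after the other. This path visits any given child with probability $O(b^{1-d})$. Any stretch of the path through bad children, together with the good children before and after it, fits in a cube of side $4$ inside the box. Since $d\geq3$, such a cube remains connected when two of its vertices are removed, so we can replace the stretch by a detour in that cube.

We obtain a flow $\Theta$ on the good children, between the two uniform measures, with $|\Theta(e)|=O(b^{1-d})$ on each edge. Its energy is at most $Cb^{2-d}$, where $C$ depends only on $d$. For each edge $e$ between good children, let $\theta_e$ be the flow given by the induction hypothesis. Then $\sum_e\Theta(e)\theta_e$ is a flow from $\nu_\sigma$ to $\nu_{\sigma'}$ with the required support. A lattice edge is used by at most $2d$ of the $\theta_e$, so the energy is at most $2dCb^{2-d}4^{-k}$. The claim follows when $2dCb^{2-d}\leq1/4$.

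Similarly, the good children of a good cell $\sigma$ of level $k+1$ are connected. There is thus a flow with $|\Theta|\leq1$ from any one of them to the uniform measure on them. It yields a flow from the measure of that child to $\nu_\sigma$, within the support of $\nu_\sigma$, with energy at most $2d^2b^{2d}4^{-k}$. For $x\in\cK$, add these flows along the cells which contain $x$. We get a flow within $\cK$ from $x$ to the measure of the top cell, with $\ell^2$-norm at most $\sum_k\sqrt2\,d\,b^d2^{-k}\leq3db^d$. Taking the difference of two such flows, we may choose $\Res_*=36d^2b^{2d}$. \QED

\proofof{Theorem \ref{T1}} (i) Let $0<\eta<1/2$. Choose $p_1$ with $2b^{4d}p_1\leq\eta$, and take $L$ and $\beta_0$ from Lemma \ref{L5} with $p=p_1^{7^d}$. Let $\beta\geq\beta_0$ and $N=\lfloor n/L\rfloor-6$. We tile a cube of side $NL$ by blocks $B^x$, $x\in\{1,\ldots,N\}^d$, such that $7B^x\subset\Lambda_n$. Any set $A$ of indices contains at least $|A|/7^d$ indices which are congruent modulo $7$, and the corresponding cubes $7B^x$ are disjoint. So Lemma \ref{L8} applies for large $n$, and provides a set $\cK$ of indices of good blocks.

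For $x\in\cK$, let $C_x$ be the large cluster of $H$ in $7B^x$, and let $V_0=\bigcup_{x\in\cK}C_x$. Then
$${\bf E}_n|V_0|\geq(1-\eta)^2(NL)^d\,.$$
If $x,y\in\cK$ are neighbors, then $C_x$ and $C_y$ both contain more than half of $B^x$, so they intersect. Fix a base point in each $C_x$. A flow on $\cK$ can be transferred to $V_0$ by replacing each edge $\{x,y\}$ by a self-avoiding path of $H$ in $C_x\cup C_y$ between the base points. The lengths of these paths, and the number of them which use a given edge, are bounded in terms of $d$ and $L$. So is the length of the path from a site of $C_x$ to its base point. Every edge of $H$ has conductance $\beta c_e\geq\beta\delta^2$. Hence all the effective resistances of the network induced on $V_0$ are at most $C/\beta$, for a deterministic constant $C$ which depends neither on $n$ nor on $\beta$.

We now apply Lemma \ref{L2}(ii) conditionally on $\xi$ and $a$. For $\beta>5C$,
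$$n^{2d}\gamma_n(\beta)\geq\sum_{u,v\in\Lambda_n}{\bf P}_n(u\lra v)\geq\sqrt{1-5C/\beta}\ {\bf E}_n\big(|V_0|^2\big)\,.$$
Therefore $\liminf_n\gamma_n(\beta)\geq(1-\eta)^4\sqrt{1-5C/\beta}$. We let $\beta\to\infty$ and then $\eta\to0$.

(ii) Since $\gamma_n(\beta)^2\leq n^{-2d}\sum_{u,v}{\bf P}_n(u\lra v)$, it suffices to show that ${\bf P}_n(u\lra v)\to0$ as $|u-v|_1\to\infty$, uniformly in $n$. We condition on $\xi$ and $a$; the conductances are then at most $y=\beta\delta^{-2}$.

For $d=2$, the effective resistance between $u$ and $v$ is at least $1/y$ times that of $\Z^2$, which tends to infinity. We conclude by Lemma \ref{L2}(i).

For the other cases, note that deleting an edge from a forest gives a forest. So any $j$ given edges are all present with probability at most $(y/(1+y))^j$. If $q=0$, then $H$ has degrees at most two and contains at most two self-avoiding paths from $u$ to $v$. Thus ${\bf P}_n(u\lra v)\leq2(y/(1+y))^{|u-v|_1}$. In general ${\bf P}_n(u\lra v)\leq\sum_{j\geq|u-v|_1}(2dy)^j$, which settles the case of small $\beta$. \QED

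\proofof{Theorem \ref{T2}} Take $\beta$ so large that $\gamma:=\liminf_n\gamma_n(\beta)>0$. A uniformly chosen particle belongs to a polymer of size at least $k$ with probability at least $\gamma_n(\beta)-kn^{-d}$. The event $\{|T_0|\geq k\}$ depends on finitely many edges, so ${\bf P}(|T_0|\geq k)\geq\gamma$ for every $k$. This is the first assertion.

Deleting an edge divides the weight \eqref{Emodel} by at most $C\beta$, where $C$ depends only on $w$ and $\mu$. So for every edge $e$ and every measurable $f\geq0$,
\begin{equation}\label{Edel}
{\bf E}\big(f(F\setminus\{e\})\,{\bf 1}_{\{e\in F\}}\big)\leq C\beta\,{\bf E}(f(F))\,.
\end{equation}
Indeed this holds in finite volume, passes to the limit for local $f$, and then extends to all $f$. By the argument of Burton and Keane \cite{BK}, each tree of a translation invariant forest of $\Z^d$ has at most two ends a.s. Deleting an edge of the bi-infinite path of a two-ended tree leaves two one-ended trees. Since infinite trees occur, \eqref{Edel} and translation invariance show that $T_0$ is one-ended with positive probability.

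If $T_v$ is one-ended, let $\Gamma_v$ be the unique infinite self-avoiding path from $v$ in $F$; otherwise let $\Gamma_v=\emptyset$. By translation invariance,
$${\bf E}\big({\rm Card}\{v:0\in\Gamma_v\}\big)={\bf E}\big({\rm Card}\{v:v\in\Gamma_0\}\big)=\infty\,.$$
When it is not empty, $\{v:0\in\Gamma_v\}$ is the tree of $0$ in $F\setminus\{e\}$, where $e$ is the first edge of $\Gamma_0$, and this tree is finite. Apply \eqref{Edel} to $f=|T_0|{\bf 1}_{\{|T_0|<\infty\}}$ and sum over the $2d$ edges at the origin. We get ${\bf E}(f)=\infty$. \QED

Let us comment on particles with fewer than two arms, which we have excluded. The estimate \eqref{Egoal} involves only the arms of $(7L)^d$ particles, and neither Lemma \ref{L1} nor the deduction of a giant polymer from \eqref{Egoal} uses a lower bound on the $\xi_v$. So if $d\geq3$ and $q>0$, a giant polymer still appears at large activity for every finitely supported law on $\Z_+$ which is close enough to $\mu$ in total variation. On the other hand, \eqref{EMR} cannot be the criterion for all such laws. It may hold while the particles which have arms are too sparse to percolate on $\Z^d$.

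We finally return to the mean-field models. In the supercritical configuration model with bounded degrees, cycles form in the giant component, and the finite clusters are described by sub-critical Galton-Watson trees. This is Flory's picture. Stockmayer predicted instead that, if cycles remain forbidden, the finite polymers keep a critical distribution after gelation. Theorem \ref{T2} shows that the lattice system follows Stockmayer in the sense that their weight-average size stays infinite. For the arboreal gas at large $\beta$, much more precise asymptotics are obtained in \cite{BCH}, and our method does not recover them. Nor does it show that a single critical activity separates the two phases in Theorem \ref{T1}, which is conjectured in \cite{BCHS} for the arboreal gas.

\end{document}
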